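\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{prob}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\iv}{^{-1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fill}{\mathrm{Fill}}
\newcommand{\sys}{\mathrm{sys}}

\begin{document}

\title{Conjugacy problem and dimension of groups\\ with quadratic Dehn function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a group with a finite $3$-dimensional classifying space, quadratic Dehn function and undecidable conjugacy problem. We prove that in cohomological dimension $2$ a quadratic Dehn function makes the conjugacy problem decidable. So Rips' problem has a positive answer exactly in dimensions at most $2$. We also give a counterexample which is linear over $\Z$ and is the fundamental group of a closed aspherical manifold.
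\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fix a finite presentation of a group. A word representing the identity is freely equal to a product of conjugates of relators and their inverses, and the least possible number of factors is the \emph{area} of the word. The \emph{Dehn function} assigns to $n$ the largest area of such a word of length at most $n$. Its growth type does not depend on the presentation.

A group with subquadratic Dehn function is hyperbolic (see \cite{Bow}), so its conjugacy problem is decidable. The next possible growth type is quadratic. A quadratic upper bound holds for automatic groups \cite{Eps}, CAT(0) groups \cite{BH}, free-by-cyclic groups \cite{BG} and many solvable groups \cite{CT}. In 1994 Rips asked the following.

\begin{prob}[Rips]\label{p:rips}
Is the conjugacy problem decidable in all finitely presented groups with quadratic Dehn function?
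\end{prob}

Olshanskii and Sapir \cite{OS20} gave a negative answer using $S$-machines. Torsion is essential in their example: they showed later that conjugacy of elements of infinite order is decidable in it \cite{OS22}. In particular that group has infinite cohomological dimension. We know of no earlier torsion-free, or residually finite, counterexample.

There was also evidence for a positive answer. Rips proposed a heuristic argument, recorded in \cite{OS06, OS20}. One glues together many copies of a long annular diagram, and the quadratic inequality should then force the annulus to be thin. The argument is incomplete because the glued diagram need not have minimal area. Olshanskii and Sapir made it rigorous for a class of multiple HNN extensions of free groups \cite{OS06}, and they suggested in \cite{OS20} that it should succeed under some asphericity assumption.

We show that asphericity is not enough in dimension $3$, and that it is enough in dimension $2$.

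\begin{theorem}\label{t:three}
There exists a group $G$ with a finite $3$-dimensional $K(G,1)$, quadratic Dehn function and undecidable conjugacy problem.
\end{theorem}

\begin{theorem}\label{t:two}
Let $H$ be a finitely presented group of cohomological dimension at most $2$ whose Dehn function is at most quadratic. Then the conjugacy problem in $H$ is decidable. Moreover, conjugate words of length at most $n$ have a conjugator of length at most $2^{2^{Cn}}$, where $C$ depends only on the presentation.
\end{theorem}

The group $G$ is torsion-free, and by Theorem \ref{t:two} its cohomological dimension is exactly $3$. The groups $G\times\Z^{d-3}$ then give the following.

\begin{cor}
Problem \ref{p:rips} has a positive answer for groups of finite cohomological dimension $d$ if and only if $d\le 2$.
\end{cor}

The quadratic bound in Theorem \ref{t:two} cannot be relaxed to $n^2\log n$: the group from \cite{OS06} with that Dehn function and undecidable conjugacy problem is a multiple HNN extension of a free group, so it has dimension $2$. Theorem \ref{t:two} covers all finite aspherical presentations with quadratic Dehn function, in particular those of torsion-free one-relator groups. It recovers the decidability of the conjugacy problem for free-by-cyclic groups and $2$-dimensional Artin groups from their quadratic inequalities \cite{BG, HO}. It also has the following consequence.

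\begin{cor}
Every automatic group of cohomological dimension at most $2$ has decidable conjugacy problem.
\end{cor}

For general automatic groups this is a well-known open question \cite[Question 2.5.8]{Eps}; see the recent survey \cite{BRS}. We do not settle it in dimensions $3$ and higher. The combable groups with undecidable conjugacy problem found by Bridson \cite{Bri} come with a cubic bound on the Dehn function.

Our last theorem shows that neither linearity nor a manifold structure restores decidability.

\begin{theorem}\label{t:linear}
There exists a closed aspherical smooth $16$-manifold whose fundamental group is linear over $\Z$ (hence residually finite), has quadratic Dehn function and has undecidable conjugacy problem.
\end{theorem}

To explain the construction of $G$, we begin with a small example. Let $a$ and $b$ commute, and let $sa^2s\iv=a^3$ and $s(ba)s\iv=ba^2$. Then
$$s(ba^{2k+1})s\iv=ba^{3k+2}.$$
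So if $ba^m$ stores the integer $m$, then conjugation by $s$ executes the rule $2k+1\mapsto 3k+2$. It goes back to Conway \cite{Con} that finitely many rules of this kind can simulate a counter machine. We take one letter $s_i$ for each rule. We also add a letter $t$ which commutes with all the $s_i$ and conjugates $a$ to a proper power of itself. The letter $t$ does not disturb the computation. However, it makes the length of $(ba^m)^k$ at most $k+O(\log (k|m|+1))$, so high powers of the configurations are short even when $m$ is huge.

Geometrically, $G$ is a line bundle over a product of two trees, and the unit of length in the fibers varies exponentially. The main task is to fill a rectangle. Each of its squares contributes an error in the fiber direction, which we call a \emph{charge}. We move all charges to places where the unit of length is so large that they become negligible. To make room for this we attach spurs to the sides of the rectangle. Lemma \ref{l:peaks} shows that spurs of linear total length suffice.

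In Theorem \ref{t:two} we replace diagrams by $2$-chains. In dimension $2$ one can choose fillings linearly and equivariantly, a fact used by Gersten \cite{Ger}. This repairs the gluing step in Rips' argument and gives a thin $2$-chain between closed paths labeled by conjugate words $u$ and $v$. But a chain is not an annulus. A thin cross-section might consist of a short conjugate of $u^3$ and a distant short conjugate of $u^{-2}$. Most of Section \ref{s:two} is devoted to excluding this, by passing to finite cyclic covers.

Theorem \ref{t:linear} combines two known ideas. One is the undecidable orbit problem which Bogopolski, Martino and Ventura \cite{BMV} obtained from Mihailova's subgroup \cite{Mih}. The other is the method of contractions of Gromov \cite{Gr} and of Cornulier and Tessera \cite{CT}.

Throughout the paper, constants in $O(\cdot)$ depend only on the group and the generators or presentation under consideration. Section \ref{s:two} is independent of the other sections and has its own notation.

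\section{Counter machines}\label{s:machines}

A \emph{two-counter machine} has finitely many states, one of which is the halting state, and two counters holding non-negative integers. Every other state $j$ has one instruction, of one of two types:
\begin{itemize}
\item add $1$ to a specified counter and go to state $j'$;
\item if a specified counter is positive, subtract $1$ from it and go to state $j'$; otherwise go to state $j''$.
\end{itemize}
By Minsky's theorem \cite[Chapter 14]{Min}, there is such a machine whose set of eventually halting configurations is not recursive. We may assume that it empties both counters before halting. Number its states $1,\dots,N-1$, with $1$ the halting state. We add a state $0$ whose instruction is to add $1$ to the first counter and stay in state $0$.

A \emph{rule} is a map between arithmetic progressions,
$$r+pk\mapsto r'+qk\qquad (k\in\Z),$$
where $p,q\ge1$ and $r,r'$ are integers. Encode the configuration with state $j$ and counters $x_1,x_2$ by the integer $j+N2^{x_1}3^{x_2}$. For a given instruction, let $\pi=2$ if it uses the first counter and $\pi=3$ otherwise. An instruction of the first type gives the rule $j+Nk\mapsto j'+N\pi k$. An instruction of the second type gives the rules
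$$j+N\pi k\mapsto j'+Nk,\qquad j+Ne+N\pi k\mapsto j''+Ne+N\pi k\quad(0<e<\pi).$$
List all these rules as $r_i+p_ik\mapsto r_i'+q_ik$, $i\in I$. The index $i=0$ is given to the rule $Nk\mapsto 2Nk$ of state $0$. All $p_i,q_i$ belong to $\{N,2N,3N\}$.

Let $\approx$ be the smallest equivalence relation on $\Z$ with $r_i+p_ik\approx r_i'+q_ik$ for all $i$ and $k$.

\begin{lemma}\label{l:machine}
The set $\{m\in\Z: m\approx N+1\}$ is not recursive.
\end{lemma}

\begin{proof}
The domains of the rules are disjoint, so the rules form a partial map $\Phi$ of $\Z$. It sends the code of a configuration to the code of the next one. It is undefined at $N+1$, the code of the halting configuration. If $\Phi(m)$ is defined, then the forward orbit of $m$ reaches $N+1$ if and only if that of $\Phi(m)$ does. Hence $m\approx N+1$ exactly when the forward orbit of $m$ reaches $N+1$. For the code of a configuration, this means that the machine halts.
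\end{proof}

\section{Groups and graphs}

\subsection{The groups}

Fix a prime $\ell$ not dividing $6N$, and put
$$E=\la a,b,t\mid bab\iv=a,\ tat\iv=a^\ell\ra.$$
This is a double HNN extension of $\la a\ra$. Let $T$ be its Bass--Serre tree, and let $o$ be the base vertex, with stabilizer $\la a\ra$. The neighbors of $o$ are $b^{\pm1}o$, $t\iv o$ and $a^jto$ ($j\in\Z/\ell$).

For $r\in\Z$ and $p\ge1$ not divisible by $\ell$, define an endomorphism of $E$ by
$$\phi_{p,r}\colon\quad a\mapsto a^p,\quad b\mapsto ba^r,\quad t\mapsto t.$$

\begin{lemma}\label{l:phi}
Let $\phi=\phi_{p,r}$. The map $\bar\phi\colon eo\mapsto\phi(e)o$ is an automorphism of $T$. The endomorphism $\phi$ is injective, $E=\phi(E)\la a\ra=\la a\ra\phi(E)$, and $\phi(E)\cap\la a\ra=\la a^p\ra$.
\end{lemma}

\begin{proof}
The map $\bar\phi$ is well defined and $\phi$-equivariant. It fixes $o$, $b^{\pm1}o$ and $t\iv o$, and it sends $a^jto$ to $a^{pj}to$. So it is a locally bijective map of a tree to itself, hence an automorphism. Its surjectivity gives $E=\phi(E)\la a\ra$, and inverting gives $E=\la a\ra\phi(E)$. Its injectivity shows that $\phi(e)\in\la a\ra$ implies $e\in\la a\ra$. The remaining claims follow.
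\end{proof}

The group $G$ is obtained from $E$ by adding generators $s_i$ ($i\in I$) and relations
\begin{equation}\label{e:rel}
s_ia^{p_i}s_i\iv=a^{q_i},\qquad s_i\,ba^{r_i}s_i\iv=ba^{r_i'},\qquad s_its_i\iv=t.
\end{equation}
By Lemma \ref{l:phi}, $G$ is a multiple HNN extension of $E$, in which $s_i$ conjugates $\phi_{p_i,r_i}(e)$ to $\phi_{q_i,r_i'}(e)$ for all $e\in E$.

\begin{lemma}\label{l:dim}
There is a finite $3$-dimensional $K(G,1)$.
\end{lemma}

\begin{proof}
A graph of aspherical complexes with $\pi_1$-injective attaching maps is aspherical. Applied to circles, this gives a finite $2$-dimensional $K(E,1)$. Applied to copies of that complex, it gives the required $K(G,1)$.
\end{proof}

The action of $E$ on $T$ extends to $G$ if $s_i$ acts as $\bar\phi_{q_i,r_i'}\circ\bar\phi_{p_i,r_i}\iv$. Each $s_i$ fixes $o$. Let $T'$ be the Bass--Serre tree of the HNN extension (\ref{e:rel}), with base vertex $o'$ stabilized by $E$. By Lemma \ref{l:phi}, every neighbor of $o'$ has the form $a^js_i^{\pm1}o'$ with $0\le j<3N$.

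Let $Y$ be the $1$-skeleton of $T\times T'$. Then $G$ is transitive on the vertices of $Y$, and the stabilizer of $(o,o')$ is $\la a\ra$. Every neighbor of $g(o,o')$ has the form
\begin{equation}\label{e:nbr}
ga^jf(o,o'),\qquad f\in\{b,t,s_i\}^{\pm1},\quad 0\le j<\max(\ell,3N).
\end{equation}
The subgroup generated by $a$ and the $s_i$ fixes $o$ and is transitive on the vertices of $T'$. Hence it is the whole stabilizer of $o$ in $G$.

\subsection{Area in graphs}

Given a connected graph and a number $R_0$, attach a $2$-cell along every closed path of length at most $R_0$. The \emph{area} of a closed path is its area in the resulting complex. We call the graph \emph{quadratic} if, for some $R_0$, closed paths of length $n$ have area $O(n^2)$. This property is invariant under quasi-isometries, and local finiteness is not required \cite[III.H.2]{BH}. So a finitely presented group quasi-isometric to a quadratic graph has at most quadratic Dehn function. We always take $R_0$ sufficiently large.

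The next lemma is known as Gromov's trick \cite{Gr, CT}.

\begin{lemma}\label{l:trick}
Suppose that some paths in a graph, including the trivial ones, are called standard. Assume that any two vertices at distance $n$ are joined by a standard path of length $O(n)$. Assume also that a closed path of length $n$ has area $O(n^2)$ whenever it is a product of three standard paths. Then the graph is quadratic.
\end{lemma}

\begin{proof}
Choose such a standard path for every ordered pair of vertices. Let $x_0,\dots,x_{2^k}=x_0$ be a closed path, where we allow repetitions of vertices. Replacing its steps by the chosen paths costs $O(2^k)$. For $j=1,\dots,k$ in turn, replace the two chosen paths leading from $x_{i2^j}$ to $x_{(i+1)2^j}$ by the single chosen path. One replacement uses two triangles, one of them degenerate, and costs $O(4^j)$. The total cost is $\sum_j2^{k-j}O(4^j)=O(4^k)$.
\end{proof}

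\subsection{A model for the Cayley graph of \texorpdfstring{$G$}{G}}

Let $a$ and $b$ act on $\R^2$ as the translations by $(1,0)$ and $(0,1)$. Let $t$ act as multiplication by $\ell$, and let $s_i$ act by the matrix
$$\begin{pmatrix}\lambda_i&\mu_i\\0&1\end{pmatrix},\qquad \lambda_i=q_i/p_i,\quad \mu_i=r_i'-\lambda_ir_i.$$
All defining relations hold, so $G$ acts on $\R^2$. Write the action of $g\in G$ as
$$v\mapsto\rho\begin{pmatrix}\lambda&\mu\\0&1\end{pmatrix}v+\begin{pmatrix}x\\ \xi\end{pmatrix}.$$
This defines five functions $\rho,\lambda,\mu,x,\xi$ on $G$. Right multiplication by a generator changes them as follows, the unlisted ones staying the same:
\begin{equation}\label{e:right}
\begin{array}{ll}
a\colon\ x\mapsto x+\rho\lambda;\qquad & b\colon\ (x,\xi)\mapsto(x+\rho\mu,\ \xi+\rho);\\[2pt]
t\colon\ \rho\mapsto\ell\rho; & s_i\colon\ (\lambda,\mu)\mapsto(\lambda\lambda_i,\ \mu+\lambda\mu_i).
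\end{array}
\end{equation}
So $\rho(g)$ and $\xi(g)$ depend only on $go$, while $\lambda(g)$ and $\mu(g)$ depend only on $go'$. We regard them as functions on the vertices of $T$ and $T'$. We call $\rho$ and $\lambda$ the \emph{scales} of these vertices.

Formulas (\ref{e:nbr}) and (\ref{e:right}), together with $\lambda_0=2$ and $\mu_0=0$, give two properties.
\begin{itemize}
\item[(P1)] Along an edge of either tree, the scale changes by a factor between $1/\ell$ and $\ell$. Along an edge of $T$, $\xi$ changes by $O(\rho)$. Along an edge of $T'$, $\mu$ changes by $O(\lambda)$.
\item[(P2)] From every vertex of $T$ (of $T'$) there starts an edge along which the scale is at least doubled and $\xi$ (respectively $\mu$) does not change. We call such edges, and paths formed by them, \emph{rising}.
\end{itemize}

For equal or adjacent vertices $P=(y,y')$ and $Q=(z,z')$ of $Y$, put
$$\Lambda(P)=\rho(y)\lambda(y'),\qquad \theta(P,Q)=\mu(y')\big(\xi(z)-\xi(y)\big).$$
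Note that $\theta(Q,P)=-\theta(P,Q)$.

\begin{df}
The vertices of the graph $X$ are the pairs $(P,x)$, where $P$ is a vertex of $Y$ and $x\in\R$. If $P$ and $Q$ are equal or adjacent, the \emph{defect} of the pair of vertices $(P,x)$, $(Q,x')$ is
$$\frac{|x'-x-\theta(P,Q)|}{\max(\Lambda(P),\Lambda(Q))}.$$
Two distinct vertices are joined by an edge if their defect is defined and is at most $1$.
\end{df}

Two vertices with defect $D$ are joined by a path of length at most $D+2$ lying over $\{P,Q\}$. Adding a constant to $x$ is an automorphism of $X$.

\begin{lemma}\label{l:fiber}
If $(P,x)$ and $(P,x')$ are at distance at most $n$ in $X$, where $n\ge1$, then $|x'-x|\le 2^{O(n)}\Lambda(P)$.
\end{lemma}

\begin{proof}
Let $P=(y,y')$. Up to an error of at most $n\ell^n\Lambda(P)$, the number $x'-x$ is the sum of the values of $\theta$ along a closed path in $Y$ of length at most $n$. The increments of $\xi$ along this path add up to zero. So we may replace $\mu$ by $\mu-\mu(y')$ in the sum. By (P1), every summand is then $O(n\ell^{2n}\Lambda(P))$.
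\end{proof}

\begin{lemma}\label{l:qi}
The map $g\mapsto(g(o,o'),x(g))$ is a quasi-isometry from $G$ to $X$.
\end{lemma}

\begin{proof}
By (\ref{e:right}), it sends edges of the Cayley graph to edges of $X$. The elements lying over $P=g(o,o')$ are the $ga^k$, and $x(ga^k)=x(g)+k\Lambda(P)$. So every vertex of $X$ is equal or adjacent to an image vertex in the same fiber.

It remains to bound the distance between $g$ and $h$ when their images are at distance at most $3$ and lie over equal or adjacent vertices. By (\ref{e:nbr}), some $g'$ at bounded distance from $g$ lies over the same vertex as $h$. Then $h=g'a^k$, and $k$ is bounded by Lemma \ref{l:fiber}.
\end{proof}

\section{Filling closed paths in \texorpdfstring{$X$}{X}}

\subsection{Grids}

Let $w$ and $w'$ be paths in $T$ and $T'$, of lengths $n$ and $n'$. We allow these paths to pause at a vertex. The \emph{grid} $w\times w'$ is the rectangle $[0,n]\times[0,n']$, divided into unit cells, with the vertex $(i,j)$ sent to $(w(i),w'(j))$.

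A real function $x$ on the vertices of the grid lifts them to $X$, and so assigns a defect to every edge of the grid. We lift such an edge to a shortest path among those lying over its image in $Y$. In this way the boundary of the grid lifts to a closed path in $X$.

\begin{lemma}\label{l:grid}
The lifted boundary has area $O(nn'+D)$, where $D$ is the sum of the defects of all edges of the grid.
\end{lemma}

\begin{proof}
Consider the part of $X$ lying over one cell, and let $(y,y')$ be a corner of the cell. By (P1), the function
$$((z,z'),x)\mapsto\frac{x-\mu(y')\xi(z)}{\Lambda(y,y')}$$
is a quasi-isometry from this part to $\R$, with constants independent of the cell. So a closed path of length $L$ in this part has area $O(L)$. The lifted boundary of the cell has length at most $8$ plus the sum of the defects of its sides. Summing over the cells proves the lemma.
\end{proof}

\subsection{Paths over one tree}

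A path in $X$ is a \emph{$T$-path} if its $T'$-coordinate is constant. We define \emph{$T'$-paths} symmetrically.

\begin{lemma}\label{l:one}
A closed $T$-path or $T'$-path of length $n$ has area $O(n^2)$.
\end{lemma}

\begin{proof}
Let $((w(i),y'),x_i)$, $0\le i\le n$, be a closed $T$-path, and put $\Lambda_0=\Lambda(w(0),y')$. Choose $k=O(n)$ with $2^k\ge n\ell^{2n}$, and a rising path $w'$ of length $k$ starting at $y'$. Lift the grid $w\times w'$ by $x(i,j)=x_i$. Since $\mu$ is constant along $w'$, all defects are at most $1$. The sides $i=0$ and $i=n$ have the same lift. So at cost $O(n^2)$ we may replace our path by the lift of the row $j=k$.

Along this row, $x-\mu\xi$ varies by at most $n\ell^n\Lambda_0$, while $\Lambda\ge2^k\ell^{-n}\Lambda_0$. Hence every vertex of the row is equal or adjacent to the vertex in the same fiber at which $x-\mu\xi$ has its initial value. Passing to these vertices costs $O(n)$. The new path lies in a copy of the tree $T$, so it has area $0$.

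For a $T'$-path, use a rising path in $T$ and the function $x$ in place of $x-\mu\xi$.
\end{proof}

Suppose that $|x'-x|\le2^k\Lambda(P)$. A \emph{jump of height $k$} from $(P,x)$ to $(P,x')$ is the following path. It goes along $k$ rising edges in one of the trees keeping $x$ fixed, changes $x$ to $x'$ in at most one step, and comes back. Depending on the tree, it is a $T$-jump or a $T'$-jump. By Lemma \ref{l:fiber}, two vertices in the same fiber at distance $O(n)$ are joined by jumps of both kinds of height $O(n)$.

\begin{lemma}\label{l:jump}
A $T$-jump and a $T'$-jump with the same endpoints and of heights at most $n$ form a closed path of area $O(n^2)$.
\end{lemma}

\begin{proof}
On the grid spanned by the two rising paths we have $\theta=0$. Lift this grid twice, by the constants $x$ and $x'$. On the two sides not containing the initial corner we have $\Lambda\ge|x'-x|$. So along these sides the two lifts are connected by a strip of quadrilaterals. The two lifts and the strip form the required disk.
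\end{proof}

\subsection{Placing the spurs}

\begin{lemma}\label{l:peaks}
Let $n\ge1$ and $K=\lceil\log_2n\rceil$. Let $h\colon\{0,\dots,n\}\to\Z$ satisfy $|h(i+1)-h(i)|\le1$. Then there are subsets $S_0,\dots,S_K$ of $\{0,\dots,n\}$ such that:

(a) $\sum_k2^k|S_k|=O(n)$;

(b) for all $i$ and $k$ there is $\pi_k(i)\in S_k$ with $|\pi_k(i)-i|\le4^k$, such that $h\ge h(i)-2^k$ on the closed interval between $i$ and $\pi_k(i)$.
\end{lemma}

\begin{proof}
For $c\in\Z$, a \emph{$c$-interval} is a maximal interval of integers on which $h\ge c$. Its \emph{summit} is the leftmost point at which $h$ attains its maximum on that interval. Let $i_0$ be the summit of $\{0,\dots,n\}$. Let $p(i)$ be the number of integers $c>\min h$ for which $i$ is the summit of a $c$-interval.

If $c>\min h$, then every $c$-interval is bordered by a step of $h$ between the values $c-1$ and $c$. This step determines both $c$ and the interval. Hence $\sum_ip(i)\le n$.

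Let $S_k$ consist of $i_0$, the multiples of $4^k$, and the points $i$ with $p(i)\ge2^k$. Then
$$\sum_k2^k|S_k|\le\sum_{k\le K}2^k(2+n/4^k)+2\sum_ip(i)=O(n).$$

Given $i$ and $k$, let $i'$ be the summit of the $(h(i)-2^k)$-interval containing $i$. If $h(i)-2^k\le\min h$, then $i'=i_0$. Otherwise $p(i')\ge2^k$, because $i'$ is the summit of a $c$-interval for every $c$ from $h(i)-2^k$ to $h(i)$. In both cases $i'\in S_k$. Take for $\pi_k(i)$ the first point of $S_k$ on the way from $i$ to $i'$.
\end{proof}

\subsection{Rectangles}

The following lemma is the main step in the quadratic estimate.

\begin{lemma}\label{l:rect}
Let $w$ and $w'$ be paths of length $n\ge1$ in $T$ and $T'$. There are paths $\hat w$ and $\hat w'$ with the same endpoints as $w$ and $w'$, and a lift of the grid $\hat w\times\hat w'$ whose boundary has length $O(n)$ and area $O(n^2)$.
\end{lemma}

\begin{proof}
{\bf Step 1. The spurs.} Apply Lemma \ref{l:peaks} to the functions
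$$h(i)=\lfloor\log_\ell\rho(w(i))\rfloor,\qquad h'(j)=\lfloor\log_\ell\lambda(w'(j))\rfloor.$$
This gives sets $S_k$, $S_k'$ and maps $\pi_k$, $\pi_k'$. Fix an integer $d$ with $2^d\ge\ell^4$. For each $i\in\bigcup S_k$, take the largest $k$ with $i\in S_k$. Insert into $w$ at position $i$ a \emph{spur}, that is, a rising path of length $d2^k$ followed by its inverse. Call the result $\hat w$, and define $\hat w'$ in the same way. Both paths have length $O(n)$.

The tips of the spurs at $\pi_k(i)$ and at $\pi_k'(j)$ have scales at least
\begin{equation}\label{e:tip}
\ell^{\,h(i)+3\cdot2^k}\qquad\text{and}\qquad\ell^{\,h'(j)+3\cdot2^k},
\end{equation}
respectively. The sum of the reciprocals of the scales along a spur is at most four times the reciprocal of the scale at its foot.

\medskip

{\bf Step 2. The charges.} Regard $\theta$ as a $1$-cochain on the grid $\hat w\times\hat w'$. The \emph{charge} of a cell is the value of the coboundary of $\theta$ on it. Up to sign, it is the increment of $\xi$ along one side times the increment of $\mu$ along the other. By (P2), it vanishes if one of these sides comes from a spur. So only $n^2$ cells can have non-zero charge.

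Fix one of them, corresponding to the steps $[i,i+1]$ of $w$ and $[j,j+1]$ of $w'$. Put $\eta=h(i)+h'(j)$. By (P1), its charge $\kappa$ is $O(\ell^\eta)$.

\medskip

{\bf Step 3. A route to the boundary.} We construct an edge path $V_0,\dots,V_m$ in the grid, from the lower left corner of this cell to the right side of the grid, such that
\begin{equation}\label{e:route}
\sum_{r=0}^m\frac1{\Lambda(V_r)}=O(\ell^{-\eta}),\qquad \Lambda(V_m)\ge\ell^{\,\eta+2n}.
\end{equation}
For $k=0,\dots,K$ in turn we make two moves. We move the first coordinate along $\hat w$ to the tip of the spur at $\pi_k(i)$. Then we move the second coordinate along $\hat w'$ to the tip of the spur at $\pi_k'(j)$.

The moves with $k=0$ contribute $O(\ell^{-\eta})$ to the sum. Consider the first move for some $k\ge1$. By (\ref{e:tip}), the resting coordinate has scale at least $\ell^{\,h'(j)+3\cdot2^{k-1}}$. The moving coordinate passes $O(4^k)$ positions of $w$, together with their spurs. By Lemma \ref{l:peaks}(b), all these positions have scale at least $\ell^{\,h(i)-2^k}$. So this move contributes $O(4^k\ell^{-\eta-2^{k-1}})$. The same bound holds for the second move. The sum of these bounds over $k$ is $O(\ell^{-\eta})$.

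Finally, move the first coordinate to the end of $\hat w$. During this move the two scales are at least $\ell^{\,h(i)-n}$ and $\ell^{\,h'(j)+3n}$, and there are $O(n)$ steps. This proves (\ref{e:route}).

\medskip

{\bf Step 4. The lift.} To each $V_r$ assign the cell with lower left corner $V_r$. If $V_r$ is on the right or top side of the grid, first decrease the corresponding coordinates by $1$. Consecutive cells are equal or share a side. So we get a path in the dual graph which starts at our cell, and we let it leave the grid through the right side of its last cell.

Put $\pm\kappa$ on an edge each time this dual path crosses it, with the sign given by the direction of crossing. We obtain a $1$-cochain whose coboundary is $\kappa$ on our cell and $0$ on all other cells. Let $\omega$ be the sum of these cochains over the $n^2$ cells. Then $\theta-\omega$ is a cocycle on a rectangle, so it is the coboundary of a function $x$. Lift the grid by $x$.

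The defect of an edge $e$ is $|\omega(e)|$ divided by the larger value of $\Lambda$ at its ends. The values of $\Lambda$ at the corners of one cell differ by a bounded factor. So by (\ref{e:route}), each charge contributes $O(1)$ to the total defect, and $O(\ell^{-2n})$ to the defect of the boundary edges. Thus the total defect is $O(n^2)$ and the total defect on the boundary is $O(1)$. The lifted boundary therefore has length $O(n)$, and its area is $O(n^2)$ by Lemma \ref{l:grid}.
\end{proof}

For paths of length $O(n)$ with the same endpoints, write $\mathbf p\sim\mathbf q$ if $\mathbf p\mathbf q\iv$ has area $O(n^2)$.

\begin{lemma}\label{l:swap}
Let $\mathbf p'\mathbf p$ be a path of length at most $n$, where $\mathbf p'$ is a $T'$-path and $\mathbf p$ is a $T$-path. Then $\mathbf p'\mathbf p\sim\mathbf q\mathbf q'$ for a $T$-path $\mathbf q$ and a $T'$-path $\mathbf q'$ of length $O(n)$.
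\end{lemma}

\begin{proof}
In this proof, primed letters denote $T'$-paths and unprimed letters denote $T$-paths. Apply Lemma \ref{l:rect} to the projections of $\mathbf p$ and $\mathbf p'$, padded by pauses. Add a constant to $x$ so that the lifted grid starts at the initial vertex of $\mathbf p'$. Its four sides give a relation $\mathbf r'\mathbf r\sim\mathbf q\mathbf u'$.

The paths $\mathbf r'$ and $\mathbf p'$ end in the same fiber. Let $\mathbf j_1$ and $\mathbf j_1'$ be jumps of height $O(n)$ from the end of $\mathbf r'$ to the end of $\mathbf p'$. Similarly, let $\mathbf j_2$ and $\mathbf j_2'$ be jumps from the end of $\mathbf r$ to the end of $\mathbf p$. By Lemmas \ref{l:one} and \ref{l:jump},
\[
\mathbf p'\mathbf p\sim\mathbf r'\mathbf j_1'\mathbf p\sim\mathbf r'\mathbf j_1\mathbf p\sim\mathbf r'\mathbf r\,\mathbf j_2\sim\mathbf q\,(\mathbf u'\mathbf j_2').\qedhere
\]
\end{proof}

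\section{Proof of Theorem \ref{t:three}}

\subsection{The Dehn function of \texorpdfstring{$G$}{G}}

\begin{lemma}\label{l:dehn}
The Dehn function of $G$ is quadratic.
\end{lemma}

\begin{proof}
Call a path in $X$ standard if it is a $T$-path followed by a $T'$-path. Two vertices at distance $n$ are joined by a standard path of length $O(n)$: lift a geodesic of $T$ and then a geodesic of $T'$ with zero defects, and finish with a $T'$-jump.

Consider a closed path of length $n$ which is a product of three standard paths. Two applications of Lemma \ref{l:swap} turn it into a closed standard path $\mathbf q\mathbf q'$ of length $O(n)$. The two endpoints of $\mathbf q$ lie in one fiber. By Lemma \ref{l:one}, we may replace $\mathbf q$ by a $T$-jump and $\mathbf q'$ by a $T'$-jump. By Lemma \ref{l:jump}, the area is $O(n^2)$.

So $X$ is quadratic by Lemma \ref{l:trick}, and Lemma \ref{l:qi} gives the upper bound for $G$. The group $G$ contains $\la a,b\ra\cong\Z^2$, so it is not hyperbolic. This gives the lower bound \cite{Bow}.
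\end{proof}

\subsection{The conjugacy problem in \texorpdfstring{$G$}{G}}

\begin{lemma}\label{l:conjE}
(1) If $ba^m$ and $ba^{m'}$ are conjugate in $E$, then $m=m'$.

(2) If $\phi_{p,r}(e)$ is conjugate in $E$ to $ba^m$, then $m=r+pk$ for an integer $k$, and $e$ is conjugate in $E$ to $ba^k$.
\end{lemma}

\begin{proof}
(1) The element $ba^m$ acts on $\R^2$ as the translation by $(m,1)$, and the elements of $E$ have scalar linear parts.

(2) Let $\phi=\phi_{p,r}$ and $\phi(e)=f\,ba^mf\iv$. By Lemma \ref{l:phi}, $f=\phi(f_1)a^j$ for some $f_1$ and $j$. Since $a$ commutes with $ba^m$, we get $ba^m=\phi(f_1\iv ef_1)$. Hence $a^{m-r}\in\phi(E)\cap\la a\ra=\la a^p\ra$. So $m=r+pk$ and $ba^m=\phi(ba^k)$. By injectivity, $f_1\iv ef_1=ba^k$.
\end{proof}

\begin{lemma}\label{l:conj}
The elements $ba^m$ and $ba^{m'}$ are conjugate in $G$ if and only if $m\approx m'$.
\end{lemma}

\begin{proof}
By (\ref{e:rel}), $s_i$ conjugates $ba^{r_i+p_ik}$ to $ba^{r_i'+q_ik}$. This proves one implication.

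Conversely, let $g\iv ba^mg=ba^{m'}$. Then $ba^m$ fixes $o'$ and $go'$, so it fixes the geodesic between them in $T'$. Write the vertices of this geodesic as $g_0o',\dots,g_do'$, where $g_0=1$ and $g_{j+1}=g_je_js_{i_j}^{\pm1}$ with $e_j\in E$. All the elements $c_j=g_j\iv ba^mg_j$ lie in $E$.

By Britton's lemma, $e_j\iv c_je_j$ and $c_{j+1}$ are equal, in some order, to $\phi_{p_i,r_i}(e)$ and $\phi_{q_i,r_i'}(e)$, where $i=i_j$ and $e\in E$. By Lemma \ref{l:conjE}(2) and induction on $j$, the element $c_j$ is conjugate in $E$ to some $ba^{m_j}$ with $m_j\approx m$. Since $g\in g_dE$, Lemma \ref{l:conjE}(1) gives $m_d=m'$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{t:three}.} The conjugacy problem in $G$ is undecidable by Lemmas \ref{l:machine} and \ref{l:conj}. The other assertions are Lemmas \ref{l:dim} and \ref{l:dehn}. \hfill$\Box$

\section{Groups of dimension two}\label{s:two}

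Let $H$ be as in Theorem \ref{t:two}; in particular, $H$ is torsion-free. Let $W$ be the Cayley complex of a finite presentation of $H$. Let $r_0\ge1$ bound the lengths of the relators.

Distances are measured in $1$-skeleta, and a cell always means a $2$-cell. The norm $\|c\|$ of a chain is the sum of the absolute values of its coefficients. The \emph{cells of $c$} are those with non-zero coefficient. We say that $c$ \emph{lies within $\rho$} of a vertex if all vertices of its cells do.

\subsection{Canonical fillings}

Since $H$ has cohomological dimension at most $2$, the $\Z H$-module $Z_1(W)$ of $1$-cycles is projective \cite[VIII.2]{Bro}. So the boundary map $C_2(W)\to Z_1(W)$ has a $\Z H$-linear section, which we denote by $\Fill$. Put $\Pi=\Fill\circ\partial$. Then $\Pi^2=\Pi$, $\partial\Pi=\partial$, and $\Pi$ vanishes on $2$-cycles.

The second part of the next lemma is a homological form of Papasoglu's linear isodiametric inequality \cite{Pap}.

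\begin{lemma}\label{l:fill}
Every integral $1$-cycle $\zeta$ in $W$ satisfies $\|\Fill(\zeta)\|=O(\|\zeta\|^2)$. There is $C_0\ge1$ such that, for every closed path $\gamma$ of length $L$ at a vertex $x$, the chain $\Fill(\gamma)$ lies within $C_0L$ of $x$.
\end{lemma}

\begin{proof}
There are finitely many orbits of cells. So $\Pi$ has bounded norm, and for some $D\ge r_0$, each chain $\Pi(\sigma)$ lies within $D$ of every vertex of the cell $\sigma$. The cycle $\zeta$ is a sum of closed paths of total length $\|\zeta\|$. Applying $\Pi$ to their van Kampen diagrams proves the first claim.

Let $c=\Fill(\gamma)$. Let $c_r$ be the part of $c$ on the cells at distance at least $r$ from $x$, and put $V(r)=\|c_r\|$. For $r>L$, the boundary of $c_r$ is cancelled by the boundaries of the cells of $c-c_r$ adjacent to it. Hence $\|\partial c_r\|\le r_0(V(r-D)-V(r))$. The chain $\Fill(\partial c_r)=\Pi c_r$ agrees with $\Pi c=c$ on the cells at distance at least $r+D$. Therefore
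$$V(r+D)=O\big((V(r-D)-V(r+D))^2\big).$$
So $\sqrt{V(r-D)}-\sqrt{V(r+D)}$ is at least a positive constant whenever the integer $V(r+D)$ is non-zero. Since $V(0)=O(L^2)$, we have $V(r)=0$ for some $r=O(L)$.
\end{proof}

For $u\ne1$ in $H$, let $W_u=\la u\ra\backslash W$. Its fundamental group is $\la u\ra\cong\Z$, so every $1$-cycle in $W_u$ has a \emph{winding number}. The map $\Pi$ descends to $W_u$. Since $H_2(\Z)=0$, Hopf's theorem \cite[II.5]{Bro} shows that every integral $2$-cycle of $W_u$ is the image of a $2$-cycle of $W$. So $\Pi$ vanishes on the $2$-cycles of $W_u$ too.

Hence, for a rational $1$-cycle $\zeta$ in $W_u$ with winding number $0$, we may define $\Fill(\zeta)=\Pi c$, where $c$ is any chain with $\partial c=\zeta$. This map is linear and takes integral cycles to integral chains. It commutes with covering projections, and with taking full preimages in the finite covers $W_{u^k}\to W_u$.

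The next lemma is Rips' gluing argument, carried out for chains.

\begin{lemma}\label{l:rips}
Let $uw=wv$ in $H$, where $u\ne1$ and the words satisfy $|u|,|v|\le n\le|w|$. Let $\alpha$ and $\beta$ be the closed paths in $W_u$ labeled by $u$ and $v$ and based at $\la u\ra$ and $\la u\ra w$. Then both have winding number $1$, and $\|\Fill(\alpha-\beta)\|=O(n|w|)$.
\end{lemma}

\begin{proof}
The first claim follows from $wvw\iv=u$. Put $k=\lceil|w|/n\rceil$. The closed path $u^kwv^{-k}w\iv$ in $W$ has length at most $4kn$, and it projects to the cycle $k(\alpha-\beta)$. By Lemma \ref{l:fill} and linearity, $k\|\Fill(\alpha-\beta)\|=O(k^2n^2)$.
\end{proof}

Let $k\ge1$, and let $y$ be a vertex of $W_{u^k}$ over a vertex $x$ of $W_u$. Let $e$ be a closed path at $x$ with winding number $m\ne0$. Then $e^k$ lifts to a closed path at $y$, whose winding number in $W_{u^k}$ is again $m$. Denote by $[e,y]$ this cycle divided by $m$. It has winding number $1$. If $d$ is a path ending at $x$, and its lift ending at $y$ starts at $y'$, then
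\begin{equation}\label{e:move}
[ded\iv,y']=[e,y].
\end{equation}

It is important that the bound in the next lemma depends neither on $k$ nor on the winding numbers. Put $C_1=4C_0$.

\begin{lemma}\label{l:local}
Let $e$ and $f$ be closed paths at $x$ of length at most $\rho$, with non-zero winding numbers $m$ and $m'$. Let $c=\Fill([e,y]-[f,y])$.

(1) The projections to $W_u$ of the cells of $c$ lie within $C_1\rho$ of $x$.

(2) If $k$ divides $m$ and $m'$, then $c$ lies within $C_1\rho$ of $y$.
\end{lemma}

\begin{proof}
Choose a vertex $\hat y$ of $W$ over $y$, and let $\hat e$, $\hat f$ be the lifts of $e$, $f$ starting there. The commutator of $e$ and $f$ lifts to a closed path of length at most $4\rho$. As a cycle it equals $(1-u^{m'})\hat e-(1-u^m)\hat f$. Its canonical filling $b$ lies within $C_1\rho$ of $\hat y$. Put
$$z=u^k,\qquad S=\sum_{j=0}^{k-1}u^{mj},\qquad S'=\sum_{j=0}^{k-1}u^{m'j}.$$
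Then
\begin{equation}\label{e:comm}
\partial(SS'b)=(1-z^{m'})S\hat e-(1-z^m)S'\hat f.
\end{equation}
So the image of $SS'b$ in $W_z$ is a $2$-cycle fixed by $\Pi$, and hence is zero. Therefore $SS'b=(1-z)b_1$, where every cell of $b_1$ lies in the $\la z\ra$-orbit of a cell of $SS'b$.

The chain groups of $W$ are free $\Z[z^{\pm1}]$-modules, so we may cancel the factor $1-z$. This gives $\Pi b_1=b_1$. Now divide (\ref{e:comm}) by $1-z$ and project to $W_z$. The paths $S\hat e$ and $S'\hat f$ project to $m[e,y]$ and $m'[f,y]$. So the image of $b_1$ has boundary $mm'([e,y]-[f,y])$, and it is thus equal to $mm'c$.

It follows that every cell of $c$ is the image of a translate of a cell of $b$ by an element of $\la u^m,u^{m'}\ra$. This implies both claims.
\end{proof}

\subsection{Short closed paths along a thin chain}

In this subsection, $\alpha$ and $\beta$ are disjoint closed paths in $W_u$ with winding number $1$ and length at most $n$. We put $c=\Fill(\alpha-\beta)$.

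Let $F$ be a real function on the vertices of $W_u$. We say that a cell \emph{crosses level $\tau$} if it has a vertex with $F<\tau$ and a vertex with $F\ge\tau$.

\begin{lemma}\label{l:slice}
Suppose that $F<\tau$ on $\alpha$ and $F\ge\tau$ on $\beta$. Then there is a simple closed path with non-zero winding number, each edge of which lies on a cell of $c$ crossing level $\tau$.
\end{lemma}

\begin{proof}
Let $c'$ be the part of $c$ on the cells having a vertex with $F<\tau$. The cycle $\zeta=\alpha-\partial c'$ has winding number $1$. If an edge has an end with $F<\tau$, then its coefficient in $\zeta$ is the same as in $\alpha-\partial c=\beta$, that is, zero. Any other edge is not on $\alpha$. So if it occurs in $\zeta$, then it lies on a cell of $c'$, and this cell crosses level $\tau$. It remains to decompose $\zeta$ into simple closed paths.
\end{proof}

Let $\sys(x)$ be the least length of a closed path at $x$ with non-zero winding number. This function changes by at most $2$ along an edge. Put $\eps=1/(4C_1)$ and $C_2=5000\,r_0^2/\eps^2$.

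\begin{df}\label{d:thin}
Let $A\ge n$ and $R=\lceil C_2A\rceil$. A vertex $o$ of $W_u$ is \emph{$A$-thin} if

(a) the paths $\alpha$ and $\beta$ are at distance greater than $R$ from $o$;

(b) for every $\rho\ge1$, at most $A\rho$ cells of $c$ are at distance at most $\rho$ from $o$.
\end{df}

In the next two lemmas, $o$ is an $A$-thin vertex. We write $|x|$ and $|\sigma|$ for the distances from $o$ to a vertex $x$ and to a cell $\sigma$.

\begin{lemma}\label{l:narrow}
There is a path from the base vertex of $\alpha$ to the base vertex of $\beta$, each vertex $x$ of which satisfies $|x|\le R$ or $\sys(x)\le\eps|x|$.
\end{lemma}

\begin{proof}
Suppose not. Call a vertex $x$ \emph{wide} if $|x|\ge R/2$ and $\sys(x)\ge\eps|x|/2$. No vertex of $\alpha$ or $\beta$ is wide, because $n<\eps R/2$. Give an edge with two wide ends $x,x'$ the weight $1/\min(|x|,|x'|)$, and give all other edges weight $0$. Let $F(x)$ be the infimum of the weights of paths from the base vertex of $\alpha$ to $x$. Then $F=0$ on $\alpha$, and $F$ is constant on $\beta$.

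Every path between the base vertices passes a vertex $x$ with $|x|>R$ and $\sys(x)>\eps|x|$. All vertices within $\eps|x|/8$ of $x$ are wide. So the path continues from $x$ for at least $\eps|x|/16$ edges, each of weight at least $1/(2|x|)$. Hence $F\ge\eps/32$ on $\beta$.

Let $0<\tau\le\eps/32$, and let $\gamma$ be the path given by Lemma \ref{l:slice}. A cell $\sigma$ crossing level $\tau$ has an edge of positive weight. So it has a wide vertex, and $|\sigma|\ge R/4$. Choose a wide vertex $x$ on such a cell meeting $\gamma$. The length of $\gamma$ is at least
$$\sys(x)-r_0\ge\eps|x|/4+1.$$
Follow $\gamma$ from that cell for $\lceil\eps|x|/4\rceil$ edges. These edges are distinct. So they lie on at least $\eps|x|/(4r_0)$ cells $\sigma$ of $c$ crossing level $\tau$, and all these cells satisfy $|\sigma|\le2|x|$. Summing over the cells of $c$ that cross level $\tau$, we get
$$\sum_\sigma\frac1{|\sigma|}\ge\frac{\eps}{8r_0}.$$

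A given cell $\sigma$ crosses a set of levels of measure at most $r_0/|\sigma|$. Integrate over $\tau$, and apply Definition \ref{d:thin}(b) to the ranges $2^jR/4\le|\sigma|<2^{j+1}R/4$. We obtain
$$\frac{\eps^2}{256r_0}\le r_0\sum_{\substack{\sigma\text{ a cell of }c\\ |\sigma|\ge R/4}}\frac1{|\sigma|^2}\le r_0\sum_{j\ge0}\frac{A\,2^{j+1}R/4}{(2^jR/4)^2}=\frac{16r_0A}{R}.$$
This contradicts the choice of $C_2$.
\end{proof}

\begin{lemma}\label{l:good}
Suppose that the $A$-thin vertex $o$ belongs to a cell $\sigma$ of $c$. Then the winding numbers of the closed paths at $o$ of length at most $3C_1(R+1)$ generate $\Z$.
\end{lemma}

\begin{proof}
Suppose that all of them are divisible by some $k\ge2$. Choose a vertex $y_0$ of $W_{u^k}$ over $o$, and a cell $\sigma'$ over $\sigma$ containing $uy_0$. A path from $y_0$ to $uy_0$ projects to a closed path with winding number $1$ modulo $k$. Hence
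\begin{equation}\label{e:far}
\mathrm{dist}(y_0,uy_0)>3C_1(R+1).
\end{equation}

Let $\alpha'$ and $\beta'$ be the full preimages of $\alpha$ and $\beta$ in $W_{u^k}$. Denote by $\psi(e,y)$ the coefficient of $\sigma'$ in $\Fill(\alpha'-[e,y])$. For every $y$ over the base vertex of $\alpha$ we have $[\alpha,y]=\alpha'$, so $\psi(\alpha,y)=0$. For every $y$ over the base vertex of $\beta$ we have $[\beta,y]=\beta'$. Since $\Fill(\alpha'-\beta')$ is the full preimage of $c$, we get $\psi(\beta,y)\ne0$. We reach a contradiction by showing that $\psi$ does not change along a suitable path.

Take the path from Lemma \ref{l:narrow}. At each of its vertices $x$ with $|x|>R$, choose a closed path $e_x$ with non-zero winding number and length at most $\eps|x|$. At the two ends choose $\alpha$ and $\beta$.

Suppose that the path enters the ball of radius $R$ about $o$. Let $x_-$ be the vertex preceding the first entry, and let $x_+$ be the vertex following the last visit. Let $d_\pm$ be geodesics from $o$ to $x_\pm$; they have length $R+1$. Replace the part of the path between $x_-$ and $x_+$ by $d_-\iv d_+$. Lift the resulting path to $W_{u^k}$ so that $o$ lifts to $y_0$. If the path does not enter the ball, take any lift. We follow the values $\psi(e_x,y)$ along the lift, outside the replaced part.

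Let $x$ and $x'$ be consecutive vertices outside the replaced part, joined by an edge $d$. The closed paths $e_x$ and $de_{x'}d\iv$ have length at most $2\eps|x|$. By (\ref{e:move}) and Lemma \ref{l:local}(1), the change of $\psi$ is the coefficient of $\sigma'$ in a chain whose cells project to within $|x|/2$ of $x$. The cell $\sigma'$ is not among them, because $\sigma$ contains $o$. So $\psi$ does not change.

To pass from $x_-$ to $x_+$, consider the closed paths $d_\pm e_{x_\pm}d_\pm\iv$ at $o$. They have length at most $3(R+1)$, so their winding numbers are divisible by $k$. By (\ref{e:move}), Lemma \ref{l:local}(2) and (\ref{e:far}), $\psi$ does not change here either. This is the desired contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t:two}}

Let $u$ and $v$ be words of length at most $n$ representing conjugate non-trivial elements. Let $w$ be a shortest word with $uw=wv$, and put $L=|w|$. We may assume that $L>2n$. Take $\alpha$ and $\beta$ as in Lemma \ref{l:rips}. The integral chain $c=\Fill(\alpha-\beta)$ has at most $C_3nL$ cells, for a constant $C_3\ge1$.

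Let $C(u)$ be the centralizer of $u$. For a vertex $\la u\ra g$ of $W_u$, let $F(\la u\ra g)$ be the least length of an element of $C(u)g$. This function is integer-valued and changes by at most $1$ along an edge. It equals $0$ and $L$ at the base vertices of $\alpha$ and $\beta$. So $F\le n$ on $\alpha$ and $F\ge L-n$ on $\beta$. In particular, these paths are disjoint.

Call an integer $r$ \emph{heavy} if, for some integer $\rho\ge1$, more than $28C_3n\rho$ cells of $c$ have their minimum of $F$ in $[r-\rho,r+\rho]$. There are finitely many such intervals. By the Vitali covering lemma, we can choose disjoint ones among them, of radii $\rho_j$, whose threefold enlargements cover all heavy integers. So the number of heavy integers is at most
$$7\sum_j\rho_j\le\frac{7C_3nL}{28C_3n}=\frac L4.$$

Put $A=28C_3(1+r_0)n$ and $R=\lceil C_2A\rceil$. Let $r$ be an integer which is not heavy and satisfies $n+R<r<L-n-R$. By Lemma \ref{l:slice}, some cell of $c$ crosses level $r$. This cell has a vertex $o=\la u\ra g$ with $F(o)=r$. On a cell at distance at most $\rho$ from $o$, the minimum of $F$ differs from $r$ by at most $\lfloor\rho\rfloor+r_0$. Hence $o$ is $A$-thin.

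A closed path at $o$ with winding number $m$ is labeled by a word equal to $g\iv u^mg$. So Lemma \ref{l:good} says that the cyclic group $g\iv\la u\ra g$ is generated by a subset of the ball $B$ of radius $3C_1(R+1)$ in $H$. This leaves at most $2\cdot2^{|B|}$ possibilities for the element $g\iv ug$. That element determines the coset $C(u)g$, and therefore it determines $r$. Thus
$$\tfrac34L-2(n+R)-1\le2^{|B|+1}.$$
Since $R=O(n)$, we get $L\le2^{2^{Cn}}$ for a constant $C$.

The word problem in $H$ is decidable because the Dehn function is at most quadratic. So conjugacy can be decided by testing all conjugators up to this length. \hfill$\Box$

\section{Proof of Theorem \ref{t:linear}}

\subsection{The group and its conjugacy problem}

Let $\mathcal O=\Z[\omega]$, where $\omega=2\cos(2\pi/7)$. This is the ring of integers of a totally real cubic field. By Dirichlet's theorem, its totally positive units form a group $U\cong\Z^2$. The logarithms of the three real embeddings map $U$ onto a lattice in the plane $x_1+x_2+x_3=0$.

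Let $F\le SL_2(\Z)$ be a free subgroup of rank $2$. By \cite{Mih}, there is a finitely generated subgroup $M\le F\times F$ with undecidable membership problem. Choose a closed orientable surface $\Sigma$ of genus at least $2$ whose fundamental group $B$ maps onto $M$. Put $Q=B\times U$. This group acts on $\mathcal O^2\oplus\mathcal O^2\cong\Z^{12}$, with $B$ acting through $M$ and $U$ acting by scalars. Define
$$\Gamma=(\mathcal O^2\oplus\mathcal O^2)\rtimes Q.$$

The group $\Gamma$ is the fundamental group of a bundle of $12$-dimensional tori over $\Sigma\times S^1\times S^1$. The total space is a closed aspherical smooth $16$-manifold. Also, $\Gamma$ embeds in $(\Z^{12}\rtimes GL_{12}(\Z))\times B$. The group $B$ embeds in a right-angled Coxeter group \cite{Sco}, and such groups are linear over $\Z$. So $\Gamma$ is linear over $\Z$.

\begin{lemma}\label{l:linconj}
The conjugacy problem in $\Gamma$ is undecidable.
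\end{lemma}

\begin{proof}
Let $v\in\mathcal O^2$ be the column with entries $1$ and $\omega$. Since $1,\omega,\omega^2$ are linearly independent over $\mathbb Q$, an integer matrix with eigenvector $v$ is scalar. The only scalar matrix in $F$ is the identity.

Let $(f_1,f_2)\in F\times F$. The elements $(f_1v,f_2v)$ and $(v,v)$ are conjugate in $\Gamma$ if and only if $(f_1v,f_2v)=z(m_1v,m_2v)$ for some $z\in U$ and $(m_1,m_2)\in M$. By the previous paragraph, this holds if and only if $(f_1,f_2)\in M$.
\end{proof}

\subsection{The Dehn function of \texorpdfstring{$\Gamma$}{Gamma}}

We follow the method of \cite{CT}. The three real embeddings make $\Gamma$ a cocompact lattice in
$$\hat\Gamma=(V_1\oplus V_2\oplus V_3)\rtimes Q,\qquad V_i=\R^4,$$
where $U$ acts on $V_i$ by scalars through the $i$-th embedding. For any two indices $i,j$ there is $z\in U$ acting on both $V_i$ and $V_j$ by scalars at most $1/2$. Choose a finite symmetric generating set of $Q$ containing such elements. Together with the closed unit balls of the $V_i$, it forms a compact generating set of $\hat\Gamma$. The corresponding Cayley graph is quasi-isometric to $\Gamma$.

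For $J\subseteq\{1,2,3\}$, a \emph{$J$-word} is a word whose letters come from $Q$ and from the $V_i$ with $i\in J$. Let $C\ge2$ bound the operator norms of the generators of $Q$.

\begin{lemma}\label{l:pair}
If $|J|\le2$, then a $J$-word of length $n$ representing $1$ has area $O(n^2)$.
\end{lemma}

\begin{proof}
Take a generator $z\in U$ which acts on every $V_i$, $i\in J$, by a scalar at most $1/2$. It is central in $Q$. Conjugating the word by $z$ letter by letter costs $O(n)$, keeps the letters from $Q$, and at least halves the other letters. After $O(n)$ such steps, all letters from the $V_i$ have norm at most $1/(nC^n)$.

Now move these letters to the left end of the word. Their norms stay at most $1/n$, so each transposition is a relation of length $4$. Then sort them and add them up. All this costs $O(n^2)$. What remains is a word of length at most $n$ representing $1$ in $Q=B\times\Z^2$, and its area is $O(n^2)$.
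\end{proof}

\begin{lemma}\label{l:lindehn}
The Dehn function of $\Gamma$ is quadratic.
\end{lemma}

\begin{proof}
Call a word standard if it has the form $w_1w_2w_3q$, where $w_i$ is an $\{i\}$-word representing an element of $V_i$, and $q$ is a word in the generators of $Q$. An element of length $n$ has $V_i$-component of norm at most $nC^n$. This component is represented by a word $z^{-k}vz^k$, where $z$ contracts $V_i$, $v$ is a letter, and $k=O(n)$. So the element is represented by a standard word of length $O(n)$.

Consider a product of three standard words which has length $n$ and represents $1$. We move the three words $q$ to the right, using the free equalities $qw_i=(qw_iq\iv)q$. Next we sort the nine remaining factors by their indices. This takes a bounded number of transpositions, each costing $O(n^2)$ by Lemma \ref{l:pair}. The result is a standard word of length $O(n)$ representing $1$. Each of its four factors represents $1$, and so has area $O(n^2)$ by Lemma \ref{l:pair}.

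Lemma \ref{l:trick} now gives the upper bound. The lower bound holds because $\Gamma$ contains $\Z^2$.
\end{proof}

Lemmas \ref{l:linconj} and \ref{l:lindehn} complete the proof of Theorem \ref{t:linear}. \hfill$\Box$

\end{document}
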